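\documentclass[12pt]{amsart}
\usepackage{amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\numberwithin{equation}{section}

\def\Z{\mathbb Z}
\def\Q{\mathbb Q}
\def\R{\mathbb R}
\def\OO{\mathcal O}
\def\fo{\mathfrak o}
\def\fa{\mathfrak a}
\def\fc{\mathfrak c}
\def\bx{\mathbf x}
\def\bz{\mathbf z}
\def\bu{\mathbf u}
\def\bb{\mathbf b}
\def\bc{\mathbf c}
\def\bk{\mathbf k}
\def\bj{\mathbf j}
\def\ve{\varepsilon}
\def\le{\leqslant}
\def\ge{\geqslant}

\begin{document}

\title[The sum of divisors of quartic and cubic forms]
{The sum of divisors of binary quartic and ternary cubic forms}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $F$ be any integral binary quartic form with non-zero discriminant. We prove that
$$\sum_{\substack{1\le x,y\le X\\ F(x,y)\ne0}}\tau(|F(x,y)|)=X^2P(\log X)+O(X^{2-\delta}),$$
where $P$ is a polynomial and $\delta>0$ is absolute. Leung and Pandey recently obtained such a formula for $x^4+y^4$ by a different method. Our argument also gives Manin's conjecture with a power-saving error term for the Ch\^atelet surfaces $y^2+z^2=f(x)$. Finally, we prove an asymptotic formula with a power saving for the sum of divisors of every non-singular ternary cubic form, and in particular of $m_1^3+m_2^3+m_3^3$.
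\end{abstract}

\maketitle

\section{Introduction}

Write $\tau$ for the divisor function. For an integral form $F$ in $n$ variables, put
$$S_F(X)=\sum_{\substack{1\le x_1,\dots,x_n\le X\\ F(\bx)\ne0}}\tau(|F(\bx)|).$$
Quadratic forms are well understood. Yu \cite{Yu} evaluated $S_F(X)$ for $x_1^2+x_2^2$ with an error $O(X^{3/2+\ve})$. For $x_1^2+x_2^2+x_3^2$, Zhao \cite{Zh} sharpened a result of Guo and Zhai \cite{GZ} to
\begin{equation}\label{e11}
S_F(X)=C_1X^3\log X+C_2X^3+O(X^2\log^7X).
\end{equation}

Much less is known in higher degree. Greaves \cite{Gr} obtained a power saving for irreducible binary cubic forms. For irreducible binary quartic forms, Daniel \cite{Da} proved that
$$\sum_{0<|F(x,y)|\le X^4}\tau(|F(x,y)|)=C_FX^2\log X+O(X^2\log\log X).$$
Related sums for reducible quartic forms were evaluated, with logarithmic savings, by Heath-Brown \cite{HB} and by de la Bret\`eche and Browning \cite{BB1,BB2}. The obstacle is that an integer of size $X^2$ divides only $O(1)$ of the values on average, so that such divisors cannot be counted one at a time. Leung and Pandey \cite{LP} recently overcame this obstacle for one form. They showed that
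$$\sum_{0<x^4+y^4\le X^4}\tau(x^4+y^4)=C_1X^2\log X+C_2X^2+O(X^{2-\delta})$$
for some $\delta>0$, and they expect their method to extend to irreducible forms. To our knowledge, no other quartic form with non-zero discriminant has been treated with a power saving. We treat all of them, reducible or not.

\begin{thm}\label{thm1}
There is an absolute constant $\delta>0$ with the following property. Let $F\in\Z[x,y]$ be a quartic form with non-zero discriminant and with $r$ irreducible factors over $\Q$. Then there is a polynomial $P_F$ of degree $r$ such that
$$S_F(X)=X^2P_F(\log X)+O_F(X^{2-\delta}).$$
\end{thm}

This is a case of a more general statement. Let $\chi$ be a real Dirichlet character, possibly trivial, and let $C\ge1$. Denote by $\mathcal H(\chi,C)$ the class of functions
$$h(\bx)=\prod_{p^k\|F(\bx)}h_{p^k}(\bx)\qquad(\bx\in\Z^2,\ F(\bx)\ne0),$$
where $h_{p^k}:\Z^2\to\mathbb C$ is periodic modulo $p^k$ and
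$$|h_{p^k}(\bx)|\le(k+1)^C\ \text{ if }p^k\|F(\bx),\qquad |h_p(\bx)-1-\chi(p)|\le Cp^{-1/2}\ \text{ if }p\|F(\bx).$$
For example, let $F=F_1\cdots F_l$. Then we may take $\prod_j\tau(|F_j|)$, or the same product with $\tau$ replaced by a quarter of the number of representations as a sum of two squares. We may also restrict to coprime $x,y$.

\begin{thm}\label{thm2}
Let $F$ be as in Theorem \ref{thm1}, and let $\mathcal R\subset\R^2$ be bounded and convex. For every $h\in\mathcal H(\chi,C)$ there is a polynomial $P_h$ of degree at most $r$ such that
$$\sum_{\substack{\bx\in\Z^2\cap X\mathcal R\\F(\bx)\ne0}}h(\bx)=X^2P_h(\log X)+O(X^{2-\delta}).$$
Here $\delta>0$ is absolute, and the implied constant depends only on $F,\mathcal R,\chi,C$.
\end{thm}

Sums of this kind count rational points on the Ch\^atelet surface $y^2+z^2=F(x,1)$. Let $\mathcal N(B)$ be half the number of integer solutions of
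$$y^2+z^2=t^2F(u,v),\qquad (y,z,t)=(u,v)=1,\qquad 0<t\max(u^2,v^2)\le B.$$
This is the number of rational points of anticanonical height at most $B$; see \cite{Br}. If there is a rational point, Manin's conjecture predicts that $\mathcal N(B)\sim cB(\log B)^{\rho-1}$, where $\rho$ is the Picard rank. This was established, according to the factorization of $F$, in \cite{BBP,BB2,BT,De}, and Woo \cite{Wo} has treated all Ch\^atelet surfaces over $\Q$. The error terms in these papers save at most a power of $\log B$. We obtain the strong form of the conjecture.

\begin{thm}\label{thm3}
Let $F$ be as in Theorem \ref{thm1}. There is a polynomial $\mathcal Q_F$ such that
$$\mathcal N(B)=B\,\mathcal Q_F(\log B)+O_F(B^{1-\delta}),$$
where $\delta>0$ is absolute.
\end{thm}

By the results just quoted, $\mathcal Q_F$ has degree $\rho-1$ if the surface has a rational point.

Our last result is the cubic analogue of \eqref{e11}. This is again a critical case: Poisson summation with square-root cancellation gives only the error $O(X^{3+\ve})$. The closest earlier result known to us is Hooley's asymptotic formula for sums of two squares and three cubes \cite{Ho}, which has a logarithmic saving.

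\begin{thm}\label{thm4}
Let $F\in\Z[x_1,x_2,x_3]$ be a non-singular cubic form, and let $\varrho(q)$ be the number of its zeros modulo $q$. Define $\kappa>0$ and $\kappa'$ by $\sum_q\varrho(q)q^{-3-s}=\kappa/s+\kappa'+O(s)$ as $s\to0$. Then
$$S_F(X)=3\kappa X^3\log X+\Big(2\kappa'+\kappa\int_{[0,1]^3}\log|F(\bu)|\,d\bu\Big)X^3+O_F(X^{3-\delta}),$$
where $\delta>0$ is absolute.
\end{thm}

The exponents $\delta$ are computable but small, and we have not tried to optimize them. The method does not reach binary forms of degree five.

As in \cite{LP}, the critical divisors of a quartic form lead to the equation $\alpha\beta=x-\theta y$ in a quartic algebra, which is a pair of bilinear equations in eight variables. Leung and Pandey count its solutions by the two-dimensional delta method of Li, Rydin Myerson and Vishe \cite{LRV}, together with Rankin--Selberg theory. We instead take a second difference in the logarithm of the size of the divisor. This removes the major arcs altogether: the generating function then has square-root cancellation at \emph{every} point, as in Wilton's bound for cusp forms. We can therefore use a two-dimensional version of Jutila's circle method \cite{Ju}, in which the moduli are at our disposal. We take products of two primes, a device used by Munshi \cite{Mu} for shifted convolution sums, and Cauchy's inequality gives the saving. No automorphic forms are needed, and the main term is extrapolated from the range covered by Daniel's method.

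Theorem \ref{thm4} is proved separately in Section 7. The dual sums there are governed by cubic Dedekind zeta functions, as they are in \cite{LP}, and we use the subconvex bound of Blomer, Harcos and Michel \cite{BHM}.

\section{Preliminaries}

We write $e(z)=e^{2\pi iz}$. The letter $\ve$ denotes an arbitrarily small positive number and $A$ an absolute positive constant; both may change from one occurrence to the next. Implied constants may depend on $F,\mathcal R,\chi,C,\ve$.

Fix a smooth function $G:(0,\infty)\to[0,1]$ such that
\begin{equation}\label{e21}
G(u)+G(1/u)=1,\qquad G(u)=0\quad(u\ge2).
\end{equation}
Its Mellin transform decays rapidly on vertical lines and equals $1/s+O(s)$ near its only pole. Suppose that $\sum a(n)n^{-s}$ converges absolutely for $\Re s>0$, continues to $\Re s\ge-1/20$ with polynomial growth and with no pole except possibly at $0$, and equals $\kappa/s+\kappa'+O(s)$ near $0$. Then a contour shift gives
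\begin{equation}\label{e22}
\sum_na(n)G(n/Y)=\kappa\log Y+\kappa'+O(Y^{-1/20})\qquad\text{for all }Y>0.
\end{equation}

\begin{lemma}\label{lemma21}
Let $\Gamma$ be a lattice in a Euclidean space $E$ of dimension $n\le8$, containing $n$ independent vectors of length at most $\mu$. Let $c:\Gamma\to\mathbb C$ be periodic modulo $k\Gamma$, with mean value $\mathbb E(c)$. Let $\psi$ be a Schwartz function on $E$ whose derivatives of order $9$ have $L^1$-norm at most $J$. Then
$$\det\Gamma\sum_{\bz\in\Gamma}c(\bz)\psi(\bz)=\mathbb E(c)\int_E\psi+O\big(J(k\mu)^9\max|c|\big).$$
\end{lemma}
\begin{proof}
Apply Poisson summation to each coset of $k\Gamma$. We have $\widehat\psi(\xi)\ll J|\xi|^{-9}$, and the points of the lattice dual to $k\Gamma$ are at least $(k\mu)^{-1}$ apart.
\end{proof}

Until the end of Section 6, $F$ is as in Theorem \ref{thm1}. In proving Theorem \ref{thm2} we may make a unimodular substitution, and so assume that $a_0=F(1,0)\ne0$. The polynomial $f(T)=a_0^3F(T/a_0,1)$ is monic, integral and separable. Put
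$$K=\Q[T]/(f)=\Q[\theta]=K_1\times\dots\times K_r,\qquad \fo=\Z[\theta],\qquad V=\Q+\Q\theta.$$
Here $K_i$ is a field of degree $n_i$ with ring of integers $\OO_i$. Let $\OO=\prod\OO_i$ and $K_\R=K\otimes\R$. A subscript $i$ denotes the $i$-th component, and $N$ denotes the norm. For $\bx=(x,y)$ set
$$v(\bx)=a_0x-\theta y,\qquad\text{so that}\qquad Nv(\bx)=a_0^3F(\bx).$$
Fix an even integer $D>0$ divisible by $a_0$, by the discriminant of $f$ and by the modulus of $\chi$. Then $D\OO\subseteq\fo$. We give $K_\R$ the Euclidean structure in which $1,\theta,\theta^2,\theta^3$ is an orthonormal basis, and we let $\ell(z)$ be the coefficient of $\theta^3$ in $z$. The lattice $\fo$ is self-dual for the pairing $\ell(zz')$, and
\begin{equation}\label{e23}
V=\{z\in K:\ \ell(z)=\ell(\theta z)=0\}.
\end{equation}

By Hensel's lemma, $F$ has $O(1)$ zeros in $\mathbb P^1(\Z/p^k\Z)$. Hence the primitive $\bx$ with $d\mid F(\bx)$ lie in $O(d^\ve)$ lattices of determinant $d$. Let $\varrho(d)$ be the number of zeros of $F$ modulo $d$. If $4j<k$, the zeros modulo $p^k$ with $p^j\|\bx$ have density $O(p^{2j-k})$. The remaining zeros have density $p^{-2\lceil k/4\rceil}$. Thus
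\begin{equation}\label{e24}
\varrho(p)p^{-2}\ll p^{-1},\qquad \varrho(p^k)p^{-2k}\ll kp^{-\max(2,k/2)}\quad(k\ge2).
\end{equation}
The next lemma is a variant of the square-free sieve of Greaves \cite{Gr2}.

\begin{lemma}\label{lemma22}
Let $1\le Y\le X^{1/3}$. There are $O(X^{2+\ve}Y^{-1/4})$ vectors $\bx\ll X$ for which $F(\bx)$ is non-zero and divisible by $z^2$ for some $z>Y$.
\end{lemma}
\begin{proof}
Write $\bx=g\bx'$ with $\bx'$ primitive. We may assume that $g\le Y^{1/4}$ and $y\ne0$. Then $z'=z/(z,g^2)$ exceeds $Y^{1/2}$, and $z'^2\mid F(\bx')$. A lattice of determinant $z'^2$ contains $O(1+X^2/(gz')^2)$ primitive vectors $\bx'\ll X/g$. So the case $z\le X^{11/6}$ contributes $\ll X^\ve(X^{11/6}Y^{1/4}+X^2Y^{-1/2})$.

If $z>X^{11/6}$, then $nF(x,y)$ is a square for some $0<|n|\ll X^{1/3}$. Fix $n$ and $y$. By Weil's bound, $x$ avoids $p/2+O(\sqrt p)$ classes modulo each prime $p\nmid nyD$. The large sieve leaves $O(X^{1/2}\log X)$ values of $x$, so this case contributes $O(X^{11/6}\log X)$.
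\end{proof}

\section{The properties of two complete sums}

Let $q$ be square-free and coprime to $D$. Let $\mathcal A_q$ be the set of units of $\fo/q\fo$ of the form $a=a_1+a_2\theta$, and write $\overline a$ for the inverse of $a$. For $\bk\in\Z^2$ and $z\in\fo$ define
$$c_q(\bk)=\sum_{a\in\mathcal A_q}e\Big(\frac{a_1k_1+a_2k_2}q\Big),\qquad T_q(z)=\sum_{a\in\mathcal A_q}e\Big(\frac{\ell(\overline az)}q\Big).$$
The set $\mathcal A_q$ is stable under $(\Z/q\Z)^\times$. So neither sum changes when its argument is multiplied by an integer coprime to $q$, and both are multiplicative in $q$. The complement of $\mathcal A_p$ in $\mathbb F_p^2$ is the union of the origin and at most four lines through it. In particular $|\mathcal A_p|=p^2+O(p)$.

\begin{lemma}\label{lemma31}
We have $c_p(\bk)\ll p$ if $p\nmid\bk$, and $\sum_{\bk\bmod p}|c_p(\bk)|\ll p^2$.
\end{lemma}
\begin{proof}
The indicator function of $\mathcal A_p$ is a linear combination, with bounded coefficients, of the indicator functions of at most six subspaces. Both estimates hold for each subspace.
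\end{proof}

\begin{lemma}\label{lemma32}
If $z\notin p\fo$, then $T_p(z)\ll p$.
\end{lemma}
\begin{proof}
This computation also underlies \cite{LP}. A punctured line in $\mathcal A_p$ contributes $p-1$ if $\ell(\overline az)$ vanishes on it, and $-1$ otherwise. With one exception, these lines are spanned by elements $x-\theta$ with $x\in\mathbb F_p$ and $f(x)\ne0$. Write $z=z(\theta)$, where $z(T)$ has degree at most $3$. Then $z(\theta)=z(x)+(\theta-x)z_1(\theta)$ with $\deg z_1\le2$, and $f(x)=(x-\theta)f_1(\theta)$ with $f_1$ monic and cubic. Therefore
$$\ell\big(z/(x-\theta)\big)=z(x)/f(x)$$
in $\mathbb F_p$, and this vanishes for at most three values of $x$.
\end{proof}

\begin{lemma}\label{lemma33}
As $\xi,\eta$ run over $\fo/p\fo$, the mean value of $T_p(\xi\eta)$ is $O(p^{-2})$, and that of $|T_p(\xi\eta)|^2$ is $O(p^2)$.
\end{lemma}
\begin{proof}
The mean value of $e(\ell(b\xi\eta)/p)$ is
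$$p^{-4}\#\{\xi\in\fo/p\fo:\ b\xi=0\}=p^{-4}|\fo/(p,b)|.$$
This is $p^{-4}$ if $b$ is a unit, which proves the first claim. It is at most $p^{-3}$ if $b$ is a unit multiple of a non-zero element $b_1+b_2\theta$. This applies to $b=\overline a-\overline{a'}=(a'-a)\overline{aa'}$ when $a\ne a'$. So the second mean value is at most $p^2+p$.
\end{proof}

\section{Estimates for the bilinear sum $S(t)$}

Let $B,H\ge2$. We call a smooth function \emph{$H$-regular} if it is supported in the ball of radius $H$ about the origin and its derivatives of order $j$ are $O_j(H^j)$ for all $j\ge0$. In this section
$$\Phi(x,y)=W(xy)\prod_{i=1}^r\Phi_i(x_i,y_i)\qquad(x,y\in K_\R),$$
where $W$ and the $\Phi_i$ are $H$-regular and, identically in $x,y\in K_i\otimes\R$,
\begin{equation}\label{e41}
\Phi_i(x,0)=\Phi_i(0,y)=0,\qquad\int_0^\infty\Phi_i(\rho x,y/\rho)\frac{d\rho}\rho=0.
\end{equation}
Let $\omega:\fo^2\to\mathbb C$ be periodic modulo a positive integer $m\le H$, with $|\omega|\le1$. Define
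$$S(t)=\sum_{\alpha,\beta\in\fo}\omega(\alpha,\beta)\Phi\Big(\frac\alpha B,\frac\beta B\Big)e(\ell(t\alpha\beta))\qquad(t\in K_\R).$$

\begin{lemma}\label{lemma41}
Uniformly for $t\in K_\R$, we have $S(t)\ll H^AB^4$.
\end{lemma}
\begin{proof}
By Fourier inversion, the factor $W(\alpha\beta/B^2)$ may be absorbed into $t$ at the cost of a factor $H^A$. We then split $\alpha,\beta$ into classes modulo $k\OO$, where $k=Dm$. On each class $\omega$ is constant, and the sum factorizes over $i$. For the rest of the proof we fix $i$ and drop it from the notation, so that $K$ is a field of degree $n$. It suffices to show that
$$\sum_{\alpha\equiv\alpha_0,\ \beta\equiv\beta_0\ (k\OO)}\Phi\Big(\frac\alpha B,\frac\beta B\Big)e(\ell(t\alpha\beta))\ll H^AB^n.$$

Let $\OO^*$ be the fractional ideal dual to $\OO$ with respect to $\ell$, and put
$$\Psi(x,z)=\int\Phi(x,y)e(-\ell(yz))\,dy,$$
$$\Lambda=\big\{(\alpha/B,\ B(u-t\alpha)):\ \alpha\in\OO,\ u\in k^{-1}\OO^*\big\}.$$
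By Poisson summation in $\beta$, our sum is a constant multiple of
$$(B/k)^n\sum_{\bz\in\Lambda}c(\bz)\Psi(\bz),$$
where $|c|\le1$ and $c$ is periodic modulo $k\Lambda$. We must show that the sum over $\Lambda$ is $O(H^A)$.

The lattice $\Lambda\subset K_\R^2$ is an $\OO$-module, and $\det\Lambda\asymp k^{-n}$. Let $\bz_1$ be a shortest non-zero vector, and put $\mu=|\bz_1|$, $E=K_\R\bz_1$ and $\Gamma=\Lambda\cap E$. Then $\Gamma$ has rank $n$ and contains $\OO\bz_1$. If $\bz\in\Lambda\setminus\Gamma$, then $\OO\bz_1+\OO\bz$ has rank $2n$, whence $\mu|\bz|\gg1/k$. So if the ball $|\bz|\le\rho$ meets $\Lambda\setminus\Gamma$, it contains $\ll(\rho/\mu)^{2n}\ll(k\rho^2)^{2n}$ points of $\Lambda$. Since $\Psi(\bz)\ll H^A(1+|\bz|)^{-17}$, the set $\Lambda\setminus\Gamma$ contributes $O(H^A)$. So does $\Gamma$ if $\mu\ge1$.

If $\mu<1$, we use $\det\Gamma\gg\mu^n$ and Lemma \ref{lemma21} to obtain
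$$\sum_{\bz\in\Gamma}c(\bz)\Psi(\bz)=\frac{\mathbb E(c)}{\det\Gamma}\int_E\Psi+O(H^A\mu^{9-n}).$$
It remains to show that the integral vanishes. The first coordinate of $\bz_1$ is either zero or invertible. In the first case $\Psi=0$ on $E$, by \eqref{e41}. In the second case $E=\{(x,\zeta x)\}$ for some $\zeta\in K_\R$, and the integral is a multiple of
$$\iint\Phi(x,y)e(-\ell(\zeta xy))\,dx\,dy.$$
Write $x=\rho\sigma$ in polar coordinates and replace $y$ by $y/\rho$. The last expression becomes
$$\int_{|\sigma|=1}\int e(-\ell(\zeta\sigma y))\int_0^\infty\Phi(\rho\sigma,y/\rho)\frac{d\rho}\rho\,dy\,d\sigma,$$
which is zero by \eqref{e41}.
\end{proof}

Put $\widehat\Phi(\xi,\eta)=\iint\Phi(x,y)e(-\ell(x\xi+y\eta))\,dx\,dy$.

\begin{lemma}\label{lemma42}
Suppose that $q$ is square-free and $(q,mD)=1$. Then
$$\sum_{a\in\mathcal A_q}S\Big(\frac aq\Big)=\frac{B^8}{q^4}\sum_{\xi,\eta\in\fo}\omega_q(\xi,\eta)T_q(\xi\eta)\widehat\Phi\Big(\frac{B\xi}{mq},\frac{B\eta}{mq}\Big),$$
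where $|\omega_q|\le1$ and $\omega_q$ is periodic modulo $m$.
\end{lemma}
\begin{proof}
Apply Poisson summation in $\alpha,\beta$ modulo $mq$. The complete sum is a product of sums modulo $m$ and modulo $q$. We call the first one $m^8\omega_q(\xi,\eta)$. The second is
$$\sum_{\alpha,\beta\bmod q}e\Big(\frac{\ell(a\alpha\beta+\overline m\alpha\xi+\overline m\beta\eta)}q\Big)=q^4e\Big(-\frac{\overline m^2\ell(\overline a\xi\eta)}q\Big).$$
Summing over $a$ completes the proof.
\end{proof}

The next lemma is our main estimate.

\begin{lemma}\label{lemma43}
We have
$$\sum_{\substack{\alpha,\beta\in\fo\\ \alpha\beta\in V}}\omega(\alpha,\beta)\Phi\Big(\frac\alpha B,\frac\beta B\Big)\ll H^AB^{4-1/50}.$$
\end{lemma}
\begin{proof}
Set
$$P_1=B^{1/8},\quad P_2=B^{11/9},\quad Q=P_1P_2=B^{97/72},\quad Z=Q/B=B^{25/72}.$$
We may assume that $B$ is large and $DH<P_1$, since otherwise the trivial bound suffices. Let $q$ run over the products $p_1p_2$ of primes with $P_j<p_j\le2P_j$, and put
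$$L=\sum_q|\mathcal A_q|\gg Q^3(\log B)^{-2}.$$
Write $S(t_1+t_2\theta)=\sum_{\bk}s(\bk)e(k_1t_1+k_2t_2)$, where $\bk\ll H^2B^2$. By \eqref{e23}, the sum to be estimated is $s(\mathbf0)$. We start from the identity
\begin{equation}\label{e42}
s(\mathbf0)=\frac1L\sum_q\sum_{a\in\mathcal A_q}S\Big(\frac aq\Big)-\frac1L\sum_{\bk\ne\mathbf0}s(\bk)\sum_qc_q(\bk).
\end{equation}

Parseval's identity and Lemma \ref{lemma41} give $\sum|s(\bk)|^2\ll H^AB^8$. A non-zero $\bk$ in our range is divisible by $O(1)$ primes exceeding $P_1$. Hence Lemma \ref{lemma31} gives
$$\sum_q|c_q(\bk)|\ll Q^2\quad(\bk\ne\mathbf0),\qquad\sum_q\sum_{\bk}|c_q(\bk)|\ll QH^4B^4.$$
By Cauchy's inequality, the last term of \eqref{e42} is
$$\ll H^AL^{-1}B^6Q^{3/2}\ll H^AB^{4-1/48}\log^2B.$$

By Lemma \ref{lemma42}, the other term on the right of \eqref{e42} equals
\begin{equation}\label{e43}
\frac{B^8}{LQ^4}\sum_q\sum_{\bz=(\xi,\eta)\in\fo^2}\omega_q(\bz)T_q(\xi\eta)\psi_q(\bz/Z),
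\end{equation}
where $\psi_q(\bz)=(Q/q)^4\widehat\Phi(Q\bz/(mq))$. Each fixed Schwartz seminorm of $\psi_q$ is $O(H^A)$.

We first consider the terms with $\xi\eta=0$, for which $T_q(\xi\eta)=|\mathcal A_q|$. These $\bz$ are the lattice points in the union of the four-dimensional spaces
$$E_I=\{\xi_i=0\ (i\in I),\ \ \eta_i=0\ (i\notin I)\},\qquad I\subseteq\{1,\dots,r\}.$$
The integral of $\widehat\Phi$ over $E_I$ is a multiple of the integral of $\Phi$ over the annihilator of $E_I$, on which $\Phi$ vanishes by \eqref{e41}. So Lemma \ref{lemma21} shows that the sum of $\omega_q(\bz)\psi_q(\bz/Z)$ over $\fo^2\cap E_I$ is $O(H^A)$. Two distinct spaces $E_I$ meet in dimension at most three, so the overlaps contribute $O(H^AZ^3)$. The contribution to \eqref{e43} is therefore
$$\ll H^AB^8Q^{-4}Z^3=H^AB^4Z^{-1}.$$

Now let $\xi\eta\ne0$, and write $\langle\bz\rangle=1+|\bz/Z|^2$. If $\xi\eta\in p_2\fo$, then $|\bz|^2\gg P_2$, and so $\langle\bz\rangle^3\gg(P_2/Z^2)^3\ge P_2$. Together with Lemma \ref{lemma32}, this gives $T_{p_2}(\xi\eta)\ll P_2\langle\bz\rangle^3$ in all cases. Hence these terms contribute to \eqref{e43} an amount
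\begin{equation}\label{e44}
\ll\frac{B^8P_2}{LQ^4}\sum_{p_2}\sum_{\bz\in\fo^2}\langle\bz\rangle^3|U(\bz)|,
\end{equation}
where
$$U(\bz)=\sum_{p_1}\omega_{p_1p_2}(\bz)T_{p_1}(\xi\eta)\psi_{p_1p_2}(\bz/Z).$$
By Cauchy's inequality, the square of the sum over $\bz$ is $\ll Z^8\sum_{\bz}\langle\bz\rangle^{11}|U(\bz)|^2$. We open the square, and for each pair $p_1,p_1'$ we apply Lemma \ref{lemma21} with $\Gamma=Z^{-1}\fo^2$ and $k=mp_1p_1'$. The error term in that lemma is
$$\ll H^AP_1^4(P_1^2/Z)^9\ll H^A.$$
By Lemma \ref{lemma33} and the Chinese remainder theorem, the mean value $\mathbb E(c)$ is $O(1)$ if $p_1\ne p_1'$ and $O(P_1^2)$ if $p_1=p_1'$. Thus $\sum_{\bz}\langle\bz\rangle^{11}|U(\bz)|^2\ll H^AZ^8P_1^3$, and \eqref{e44} is
$$\ll H^A\frac{B^8P_2^2Z^8P_1^{3/2}}{LQ^4}\ll H^AQ^3P_1^{-1/2}\log^2B=H^AB^{4-1/48}\log^2B.$$
The lemma follows.
\end{proof}

\section{Approximations for sums over ideals}

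By an ideal we mean a product $\fa=\fa_1\times\dots\times\fa_r$ of non-zero ideals of the $\OO_i$. The lattice
$$\Lambda_\fa=\{\bx\in\Z^2:\ v(\bx)\in\fa\}$$
has a determinant $\Delta(\fa)$ which divides $N\fa$. In this section $m$ is a positive multiple of $D$. We put $\chi_m(\fa)=\chi(N\fa)$ if $(N\fa,m)=1$, and $\chi_m(\fa)=0$ otherwise. The first lemma is the lattice point argument of Greaves and Daniel \cite{Gr2,Da}.

\begin{lemma}\label{lemma51}
Let $1\le R\le X$ and $\bb\in\Z^2$. Let $\fa$ run over ideals with $(N\fa,m)=1$, $N\fa\ll X^2/R$ and $N\fa_i\ll X^{n_i/2}$ for all $i$. Let $w_\fa$ be smooth functions supported in a fixed bounded subset of $\R^2$, with $|\partial_1\partial_2w_\fa|\le J$. Then
$$\sum_\fa\bigg|\sum_{\substack{\bx\in\Lambda_\fa\\ \bx\equiv\bb\ (m)}}w_\fa\Big(\frac\bx X\Big)-\frac{X^2}{m^2\Delta(\fa)}\int w_\fa\bigg|\ll JX^{2+\ve}R^{-1/2}.$$
\end{lemma}
\begin{proof}
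Let $\bz$ be a shortest non-zero vector of $\Lambda_\fa$, so that $|\bz|\ll XR^{-1/2}$. The vectors $\bx$ run over a coset of $m\Lambda_\fa$. The number of them in a rectangle with sides $O(X)$ differs from its expected value by $O(X/|\bz|)$. By partial summation, $\fa$ contributes $O(JX/|\bz|)$.

A given $\bz$ with $F(\bz)\ne0$ arises from $O(X^\ve)$ ideals, and these $\bz$ contribute $O(JX^{2+\ve}R^{-1/2})$ in total. If $F(\bz)=0$, then exactly one component $v_i(\bz)$ vanishes, and $n_i=1$. So $\bz$ arises from $O(X^{1/2+\ve})$ ideals. Such $\bz$ lie on at most four lines and contribute $O(JX^{3/2+\ve})$.
\end{proof}

\begin{lemma}\label{lemma52}
There is a polynomial $\mathcal P_m$, of degree at most one in each variable and with coefficients $O(m^\ve)$, such that for $Y_1,\dots,Y_r\ge1$,
$$\sum_\fa\frac{\chi_m(\fa)}{\Delta(\fa)}\prod_{i=1}^rG\Big(\frac{N\fa_i}{Y_i}\Big)=\mathcal P_m(\log Y_1,\dots,\log Y_r)+O\Big(\frac{(mY_1\cdots Y_r)^\ve}{\min_iY_i^{1/20}}\Big).$$
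\end{lemma}
\begin{proof}
Define $\gamma$ by requiring $\sum_{\fc\mid\fa}\gamma(\fc)$ to be $N\fa/\Delta(\fa)$ if $(N\fa,m)=1$, and $0$ otherwise. It is multiplicative on ideals of coprime norms.

Let $N\fa=p^k$ with $p\nmid m$. The group $\OO/\fa$ is generated by $1,\theta,\theta^2,\theta^3$, and $\Delta(\fa)$ is the order of the subgroup generated by $1$ and $\theta$. The order of $1$ is at least $p^{k/4}$. If $\Delta(\fa)=p$, then $\theta$ is congruent to an integer modulo $\fa$, and so $k=1$. It follows that $\gamma(\fa)=0$ if $k=1$, and $\gamma(\fa)\ll p^{k-\max(2,k/4)}$ if $k\ge2$. For $p\mid m$, the function $\gamma$ agrees with the M\"obius function on ideals of norm $p^k$. Hence
\begin{equation}\label{e51}
\sum_\fc|\gamma(\fc)|(N\fc)^{-9/10}\ll m^\ve\prod_p\big(1+O(p^{-6/5})\big)\ll m^\ve.
\end{equation}
The sum in the lemma equals
$$\sum_\fc\frac{\chi(N\fc)\gamma(\fc)}{N\fc}\prod_{i=1}^r\ \sum_{\mathfrak b\subseteq\OO_i}\frac{\chi(N\mathfrak b)}{N\mathfrak b}G\Big(\frac{N\mathfrak b}{Y_i/N\fc_i}\Big).$$
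Apply \eqref{e22} to each inner sum, whose Dirichlet series is a Hecke $L$-function of $K_i$. On multiplying out and using \eqref{e51}, we obtain the result.
\end{proof}

From now on $m=D^4d^2$, where $d$ is a positive integer. The condition
\begin{equation}\label{e52}
d\mid F(\bx),\qquad (F(\bx)/d,\ dD)=1
\end{equation}
depends only on $\bx$ modulo $m$, and implies $F(\bx)\ne0$. For such $\bx$ we put
$$\lambda(\bx;m)=\sum_{\fa\ni v(\bx)}\chi_m(\fa).$$

\begin{lemma}\label{lemma53}
There is an absolute $\delta_1>0$ with the following property. If $\bb$ satisfies \eqref{e52}, then there is a polynomial $P_{d,\bb}$, of degree at most $r$ and with coefficients $O(d^\ve)$, such that for $X^{\delta_1}\ge m$,
$$\sum_{\substack{\bx\in X\mathcal R\\ \bx\equiv\bb\ (m)}}\lambda(\bx;m)=\frac{X^2}{m^2}P_{d,\bb}(\log X)+O(X^{2-\delta_1}).$$
\end{lemma}
\begin{proof}
Let $H$ and $R$ be small powers of $X$, to be chosen later, with $m\le H\le R$. Choose a smooth $w:\R^2\to[0,1]$ whose derivatives of order $j$ are $O_j(H^j)$, which vanishes within distance $1/H$ of the real zero set of $F$, and which agrees with the indicator function of $\mathcal R$ except within distance $O(1/H)$ of that set or of $\partial\mathcal R$. Replacing the condition $\bx\in X\mathcal R$ by the weight $w(\bx/X)$ costs $O(X^{2+\ve}/H)$. On the support of $w$, all conjugates of $v(\bu)$ have modulus $\gg1/H$ and $\ll1$.

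Let $\bx\equiv\bb$ modulo $m$, and let $m_i$ be the largest divisor of $Nv_i(\bx)$ composed of primes dividing $m$. By \eqref{e52} we have $m_i\mid a_0^3d$, and so $m_iD\mid m$. Thus $m_i$, and the class of $Nv_i(\bx)/m_i$ modulo $D$, depend only on $\bb$. Put
$$Y_i(\bu)=\big(X^{n_i}|Nv_i(\bu)|/m_i\big)^{1/2}.$$
The part of the ideal $(v_i(\bx))$ coprime to $m$ has norm $Y_i(\bx/X)^2$. We pair each of its divisors with the complementary divisor and use \eqref{e21}. As $\chi$ is real, this gives
$$\lambda(\bx;m)=\vartheta\Big(\frac\bx X\Big)\sum_{\fa\ni v(\bx)}\chi_m(\fa)\prod_{i=1}^rG\Big(\frac{N\fa_i}{Y_i(\bx/X)}\Big).$$
Here $\vartheta(\bx/X)=\prod_i\big(1+\chi(|Nv_i(\bx)|/m_i)\big)$, and $\vartheta(\bu)$ is a function of the signs of the $Nv_i(\bu)$ alone. In particular $\vartheta w$ is smooth.

For $\bj\in\{0,1,2\}^r$, define
\begin{align*}
\Sigma(\bj)&=\sum_{\bx\equiv\bb\ (m)}(\vartheta w)\Big(\frac\bx X\Big)\sum_{\fa\ni v(\bx)}\chi_m(\fa)\prod_{i=1}^rG\Big(\frac{R^{j_i}N\fa_i}{Y_i(\bx/X)}\Big),\\
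M(\bj)&=\frac{X^2}{m^2}\int(\vartheta w)(\bu)\,\mathcal P_m\Big(\log\frac{Y_1(\bu)}{R^{j_1}},\dots,\log\frac{Y_r(\bu)}{R^{j_r}}\Big)d\bu.
\end{align*}
We want to evaluate $\Sigma(\mathbf0)$. If $\bj\ne\mathbf0$, then $N\fa\ll X^2/R$, and Lemmas \ref{lemma51} and \ref{lemma52} give
\begin{equation}\label{e53}
\Sigma(\bj)-M(\bj)\ll X^{2+\ve}\big(H^AR^{-1/2}+R^AX^{-1/100}\big).
\end{equation}
Consider the second difference in every variable,
$$\Sigma^*=\sum_{\bj}\Sigma(\bj)\prod_{i=1}^r(-1)^{j_i}\binom2{j_i}.$$
The same combination of the $M(\bj)$ is zero, because $\mathcal P_m$ has degree at most one in each variable. So \eqref{e53} will hold also for $\bj=\mathbf0$ once we prove that
\begin{equation}\label{e54}
\Sigma^*\ll R^AX^{2-1/100}.
\end{equation}

The sum $\Sigma^*$ is obtained from $\Sigma(\mathbf0)$ on replacing $G$ by
$$G^*(u)=G(u)-2G(Ru)+G(R^2u).$$
This function is supported in $[\frac12R^{-2},2]$ and satisfies $\int_0^\infty G^*(u)\,du/u=0$. We now put $\Sigma^*$ into the form required by Lemma \ref{lemma43}.

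Fix an ideal $\fc\subseteq D\OO$ in each of the finitely many ideal classes, and a positive integer $g$ such that $g\fc^{-1}\subseteq\fo$ for all of them. We treat the ideals $\fa$ for which $\fa\fc$ is principal, say $\fa\fc=(\alpha)$. Then $v(\bx)\in\fa$ if and only if $gv(\bx)=\alpha\beta$ for some $\beta\in g\fc^{-1}$. By Dirichlet's unit theorem there is a smooth function $\phi_i$ on $(K_i\otimes\R)^\times$, invariant under positive scalars and compactly supported on $|Nx|=1$, whose translates by $\OO_i^\times$ sum to $1$. We may therefore sum over $\alpha$ in place of $\fa$, with the weight $\prod\phi_i(\alpha_i)$. With $B=(gX)^{1/2}$ we have
$$\frac{\alpha\beta}{B^2}=v\Big(\frac\bx X\Big),\qquad\frac{N\fa_i}{Y_i(\bx/X)}=\kappa_i\Big|\frac{N\alpha_i}{N\beta_i}\Big|^{1/2},\qquad\kappa_i=\frac{(m_ig^{n_i})^{1/2}}{N\fc_i}.$$

Choose an $H$-regular function $W$ with $W(v(\bu))=(\vartheta w)(\bu)$. Choose an $H$-regular function $W_i$ on $K_i\otimes\R$ which equals $1$ at $v_i(\bu)$ whenever $w(\bu)\ne0$, and on whose support all conjugates have modulus $\gg1/H$. Put
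$$\Phi_i(x,y)=\phi_i(x)\,\chi(\operatorname{sgn}Nx)\,W_i(xy)\,G^*\big(\kappa_i|Nx/Ny|^{1/2}\big)$$
if $xy$ is invertible, and $\Phi_i(x,y)=0$ otherwise. On the support of $\Phi_i$, all conjugates of $x$ and $y$ have modulus between $R^{-A}$ and $R^A$. So $\Phi_i$ is $R^A$-regular. The substitution $(x,y)\mapsto(\rho x,y/\rho)$ multiplies the argument of $G^*$ by $\rho^{n_i}$ and leaves the other factors unchanged. Hence \eqref{e41} holds.

Finally, let $\omega(\alpha,\beta)=\chi(N\alpha/N\fc)$ if
$$\alpha\in\fc,\qquad\beta\in g\fc^{-1},\qquad(N\alpha/N\fc,\ m)=1,$$
and the coefficients of $1$ and $\theta$ in $\alpha\beta-gv(\bb)$ are divisible by $ga_0m$ and $gm$ respectively. Otherwise let $\omega(\alpha,\beta)=0$. This function has period $O(m)$. With these choices, the part of $\Sigma^*$ belonging to $\fc$ is exactly the sum in Lemma \ref{lemma43}. This proves \eqref{e54}.

Thus \eqref{e53} holds for $\bj=\mathbf0$. In $M(\mathbf0)$ we replace $w$ by the indicator function of $\mathcal R$. The two differ on a set of area $O(1/H)$ and the singularities are logarithmic, so this costs $O(X^{2+\ve}H^{-1/2})$. The resulting integral is a polynomial $P_{d,\bb}(\log X)$ of the required kind. To finish, we take $R$ to be a sufficiently small power of $X$, and $H$ a sufficiently small power of $R$.
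\end{proof}

\section{The proof of Theorems \ref{thm1}--\ref{thm3}}

\begin{proof}[Proof of Theorem \ref{thm2}]
If $p\mid D$, put $g_{p^k}=h_{p^k}$. Otherwise put
$$g_{p^k}(\bx)=h_{p^k}(\bx)-\sum_{\fa\ni v(\bx),\ N\fa\mid p^k}\chi(N\fa).$$
Then $g_d=\prod_{p^k\|d}g_{p^k}$ is periodic modulo $d$. Expanding the product which defines $h$, we find that
$$h(\bx)=\sum_dg_d(\bx)\lambda(\bx;D^4d^2),$$
where $d$ runs over the integers satisfying \eqref{e52}. Write $d=d_1d_2$ as a product of coprime square-free and square-full parts. If $p\|F(\bx)$ and $p\nmid D$, the sum subtracted in the definition of $g_p$ is $1+\chi(p)$. So under \eqref{e52} we have
$$g_d(\bx)\ll d^\ve d_1^{-1/2}.$$

Let $Y=X^{\delta_1/10}$. If $d>Y$, then either $d_1>Y^{1/2}$, or $d_2>Y^{1/2}$ and $F(\bx)$ is divisible by $z^2$ for some $z>Y^{1/6}$. By Lemma \ref{lemma22} and the divisor bound, the terms with $d>Y$ contribute $O(X^{2+\ve}Y^{-1/24})$. For $d\le Y$ we apply Lemma \ref{lemma53} to each class $\bb$ modulo $m=D^4d^2$ satisfying \eqref{e52}. The total error is $O(Y^{5+\ve}X^{2-\delta_1})$. The main term is $X^2$ times the part $d\le Y$ of
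\begin{equation}\label{e61}
P_h(\log X)=\sum_{d=1}^\infty\frac1{m^2}\sum_{\bb}g_d(\bb)P_{d,\bb}(\log X).
\end{equation}
The $d$-th term has coefficients $\ll d_1^{-1/2}\varrho(d)d^{\ve-2}$. By \eqref{e24}, the series
$$\sum_dd^{1/5}d_1^{-1/2}\varrho(d)d^{-2}$$
converges. So \eqref{e61} converges uniformly for $h\in\mathcal H(\chi,C)$, and its tail is $O(X^\ve Y^{-1/6})$. This completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm1}]
Apply Theorem \ref{thm2} with $\chi=1$, $h_{p^k}=k+1$ and $\mathcal R=(0,1]^2$. By the prime ideal theorem, $\varrho(p)/p$ has mean value $r$ over the primes. Therefore
$$S_F(X)\ge\sum_{q\le X^{1/2}}\varrho(q)\lfloor X/q\rfloor^2-O(X^{3/2})\gg X^2\log^rX,$$
and the polynomial has degree exactly $r$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm3}]
There are $O(1)$ points with $F(u,v)=0$, and we discard them. Let $\chi$ be the non-trivial character modulo $4$. For $n\ge1$, let $\nu(t,n)$ be the number of solutions of $y^2+z^2=t^2n$ with $(y,z,t)=1$. By unique factorization in $\Z[i]$, this is zero unless all prime factors of $t$ are congruent to $1$ modulo $4$, in which case
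$$\nu(t,n)=4\prod_{p\mid t}2\prod_{p^k\|n,\ p\nmid t}(1*\chi)(p^k).$$
Hence
$$\sum_{t\ge1}\frac{\nu(t,n)}{t^s}=4E(s)h^{(s)}(n),\qquad E(s)=\frac{\zeta(s)L(s,\chi)}{(1+2^{-s})\zeta(2s)},$$
where $h^{(s)}$ is multiplicative and
$$h^{(s)}(p^k)=\begin{cases}k+1-2k/(p^s+1),&\text{if }\chi(p)=1,\\(1*\chi)(p^k),&\text{otherwise}.\end{cases}$$
For $\Re s\ge3/4$, the function $h^{(s)}(|F(\bx)|)$, restricted to primitive $\bx$, belongs to $\mathcal H(\chi,2)$. The part of $[-1,1]^2$ on which $F>0$ is a finite disjoint union of convex sets. So Theorem \ref{thm2} gives, uniformly for such $s$ and for $X\ge1$,
$$\mathcal M(X,s):=\sum_{\substack{|u|,|v|\le X,\ (u,v)=1\\F(u,v)>0}}h^{(s)}(F(u,v))=X^2P_s(\log X)+O(X^{2-\delta}).$$
Since \eqref{e61} converges uniformly, the coefficients of $P_s$ are bounded holomorphic functions of $s$. For $\Re s>1$, the Dirichlet series whose summatory function is $\mathcal N(B)$ equals
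$$4sE(s)\int_1^\infty\mathcal M(X,s)X^{-2s-1}\,dX.$$
We may assume that $\delta<1$. The last expression continues to $\Re s\ge1-\delta/4$ with no pole except at $s=1$, and it is $O(|s|^A)$ away from that point. We now use Landau's Tauberian argument. A contour shift evaluates a Riesz mean of sufficiently high fixed order with a power saving, and since $\mathcal N(B)$ is non-decreasing, finite differences remove the smoothing. This proves the theorem, with a smaller absolute value of $\delta$.
\end{proof}

\section{The proof of Theorem \ref{thm4}}

In this section $F$ is a non-singular ternary cubic form, $\mathcal C$ is the projective curve $F=0$, and $D$ is the product of the primes of bad reduction. For $\bc\in\Z^3$ we define
$$S(q,\bc)=\sum_{\bx\bmod q,\ q\mid F(\bx)}e\Big(\frac{\bc\cdot\bx}q\Big).$$
By homogeneity this is multiplicative in $q$, and $S(q,\mathbf0)=\varrho(q)$.

For $\bc\ne\mathbf0$, let $g$ be the greatest common divisor of its coordinates. Let $F_\bc$ be the binary cubic form obtained by restricting $F$ to the lattice $\bc\cdot\bx=0$. That lattice has determinant $|\bc|/g$, so the discriminant $\Delta_\bc$ of $F_\bc$ is $O(|\bc|^6)$. The curve $\mathcal C$ contains no line over $\mathbb F_p$ when $p\nmid D$, and no line over any $\Q_p$. By compactness, the content of $F_\bc$ is therefore $O(1)$.

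Let $\nu(p^l)$ be the number of zeros of $F_\bc$ in $\mathbb P^1(\Z/p^l\Z)$. By Lagrange interpolation, the zeros modulo $p^l$ of a primitive cubic form lie in at most three classes modulo $p^{\lceil l/3\rceil}$. Hence
\begin{equation}\label{e71}
\nu(p^l)\ll p^{\lfloor2l/3\rfloor}.
\end{equation}

\begin{lemma}\label{lemma71}
Let $k\ge1$, $\bc\ne\mathbf0$ and $p^j\|g$. Then $S(p^k,\bc)\ll kp^{5k/3+j/2}$. If $j=0$, then $S(p^k,\bc)\ll p^{k+\lfloor2k/3\rfloor}$. If $p\nmid gD\Delta_\bc$, then
$$S(p,\bc)=p(\nu(p)-1)+O(p^{1/2}),\qquad S(p^k,\bc)=0\quad(k\ge2).$$
Moreover, $\varrho(p)=p^2+O(p^{3/2})$ and $\varrho(p^k)\ll kp^{2k}$.
\end{lemma}
\begin{proof}
Let $M_l$ be the number of points $\bx\in\mathcal C(\Z/p^k\Z)$ with $p^l\mid\bc\cdot\bx$. The sum over the unit multiples of a point is a Ramanujan sum. So the vectors with $p\nmid\bx$ contribute
$$p^kM_k-p^{k-1}M_{k-1}$$
to $S(p^k,\bc)$. By Hensel's lemma, a point of $\mathcal C$ modulo $p^l$, with $1\le l\le k$, has $O(p^{k-l})$ lifts modulo $p^k$, and exactly $p^{k-l}$ if $p\nmid D$. Thus $p^lM_l\ll p^{k+l}$ for $l\le j$, and $p^lM_l\ll p^{k+j}\nu(p^{l-j})$ for $l>j$. By \eqref{e71}, the contribution is $O(p^{5k/3+j/3})$, and it is $O(p^{k+\lfloor2k/3\rfloor})$ if $j=0$.

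The vectors with $p\mid\bx$ contribute $1$ if $k=1$, and $p^3$ if $k=2$ and $p\mid\bc$. They contribute $p^6S(p^{k-3},\bc/p^2)$ if $k\ge3$ and $p^2\mid\bc$, and $0$ in all other cases. The first two bounds follow by induction. If $p\nmid gD\Delta_\bc$, then $\nu(p^l)=\nu(p)$ for all $l\ge1$, and $\#\mathcal C(\mathbb F_p)=p+O(\sqrt p)$ by Hasse's theorem. This gives the displayed formulae. The same decomposition with $\bc=\mathbf0$ gives the estimates for $\varrho$.
\end{proof}

\begin{lemma}\label{lemma72}
For $\bc\ne\mathbf0$ we have
\begin{equation}\label{e72}
\sum_{q\le Q}|S(q,\bc)|\ll g^{1/2}Q^2(Q|\bc|)^\ve.
\end{equation}
If $F_\bc$ is irreducible over $\Q$, then $\sum_qS(q,\bc)q^{-1-s}$ continues holomorphically to $\Re s\ge3/4$, where it is
\begin{equation}\label{e73}
\ll g^{1/2}|s|^A|\bc|^{3/4-1/700}.
\end{equation}
\end{lemma}
\begin{proof}
By Lemma \ref{lemma71}, the Euler factors of $\sum|S(q,\bc)|q^{-2-\ve}$ are $1+O(p^{-1-\ve})$ for $p\nmid g$, and $O(p^{j/2})$ for $p^j\|g$. This proves \eqref{e72}.

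Let $F_\bc$ be irreducible, and let $k$ be the cubic field that it defines. Its discriminant $d_k$ divides $\Delta_\bc$. Put $L(s)=\zeta_k(s)/\zeta(s)$. If $k$ is not Galois, this is the $L$-function of a primitive cusp form of level $|d_k|$, with non-trivial nebentypus and bounded archimedean parameters. The main theorem of \cite{BHM} then states that
$$L(s)\ll|s|^A|d_k|^{1/4-1/1889}\qquad(\Re s=1/2).$$
If $k$ is Galois, $L(s)$ is a product of two Dirichlet $L$-functions, and the same bound follows from Burgess \cite{Bu}. By the Phragm\'en--Lindel\"of principle,
$$L(s)\ll|s|^A|\bc|^{3/4-3/1889+\ve}\qquad(\Re s\ge3/4).$$
Now divide our series by $L(s)$. By Lemma \ref{lemma71}, for $\Re s\ge3/4$ the Euler factors of the quotient are $1+O(p^{-5/4})$ if $p\nmid gD\Delta_\bc$, and $O(p^{j/2})$ otherwise. So the quotient is holomorphic and $O(g^{1/2}|\bc|^\ve)$, which proves \eqref{e73}.
\end{proof}

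\begin{proof}[Proof of Theorem \ref{thm4}]
Let $H$ be a small power of $X$. By restricting $F$ to lines in a fixed rational direction on which it does not vanish, we see that $|F(\bx)|\le2X^3/H$ for only $O(X^3H^{-1/3})$ points of the box. So there is a smooth weight $w$, supported in the part of $[0,1]^3$ where $|F|\ge1/H$ and with derivatives $O_j(H^j)$ of order $j$, such that
$$S_F(X)=\sum_{\bx}w(\bx/X)\tau(|F(\bx)|)+O(X^{3+\ve}H^{-1/3}).$$
Here $0\le w\le1$, and $w=1$ on $[0,1]^3$ outside a set of volume $O(H^{-1/3})$. By \eqref{e21} we have $\tau(n)=2\sum_{q\mid n}G(q/\sqrt n)$. Poisson summation turns the weighted sum into
\begin{equation}\label{e74}
2X^3\sum_{q\ll X^{3/2}}\ \sum_{\bc\in\Z^3}q^{-3}S(q,\bc)I(q,\bc),
\end{equation}
where
$$I(q,\bc)=\int w(\bu)\,G\Big(\frac q{\sqrt{X^3|F(\bu)|}}\Big)e\Big(-\frac{X\bc\cdot\bu}q\Big)d\bu.$$
Integration by parts gives
\begin{equation}\label{e75}
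\Big(q\frac\partial{\partial q}\Big)^iI(q,\bc)\ll_{i,j}H^i\Big(1+\frac{X|\bc|}{qH}\Big)^{-j}.
\end{equation}

For $\bc\ne\mathbf0$ we split the sum over $q$ smoothly into ranges $q\asymp Q\ll X^{3/2}$. By \eqref{e75} we may assume that $|\bc|\le U=HQX^{\ve-1}$. When $F_\bc$ is irreducible, we apply Mellin inversion in $q$ and move to the line $\Re s=3/4$. Since $\sum_{0<|\bc|\le U}g^{1/2}\ll U^3$, the bounds \eqref{e73} and \eqref{e75} show that these $\bc$ contribute to \eqref{e74} an amount
$$\ll H^AX^3Q^{-5/4}U^{15/4-1/700}\ll H^AX^{3-1/1400+\ve}.$$

When $F_\bc$ is reducible, the line $\bc\cdot\bx=0$ passes through a rational point of $\mathcal C$ of height $O(U^A)$. By the Mordell--Weil theorem and the theory of the canonical height, $\mathcal C$ has $O(U^\ve)$ such points. Each is orthogonal to $O(U^2)$ of our vectors $\bc$. By \eqref{e72}, these $\bc$ contribute
$$\ll X^{3+\ve}Q^{-1}U^{5/2}\ll H^AX^{11/4+\ve}.$$

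It remains to treat $\bc=\mathbf0$. By Lemma \ref{lemma71}, the series $\sum\varrho(q)q^{-3-s}$ is $\zeta(1+s)$ times an Euler product which converges absolutely for $\Re s>-1/2$ and is positive at $s=0$. So $\kappa>0$, and by \eqref{e22} the term $\bc=\mathbf0$ of \eqref{e74} equals
$$X^3\int w(\bu)\big(3\kappa\log X+\kappa\log|F(\bu)|+2\kappa'\big)\,d\bu+O(HX^{3-3/40}).$$
Replacing $w$ by the indicator function of $[0,1]^3$ costs $O(X^{3+\ve}H^{-1/6})$. The theorem follows on taking $H$ to be a sufficiently small power of $X$.
\end{proof}

\end{document}
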